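# Existence and classification of DQ-algebroids on singular symplectic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bressler and Rojas show that a symplectic manifold has a canonical DQ-algebroid and that its DQ-algebroids are classified by $H^2(X,\mathbb C[[t]]^\times)$. We extend the holomorphic case of both statements to every complex space with symplectic singularities. The space need not be algebraic, Kähler, conical or a local complete intersection, and it need not have a symplectic resolution. We determine the whole 2-stack of quantizations. The complete invariants are a topological period and a locally constant family of arcs in $\mathfrak h/W$ along the codimension two singularities.

## 1. Introduction

Put $R=\mathbb C[[t]]$ and $\mathbb Z(1)=2\pi i\mathbb Z$. Complex spaces are Hausdorff and second countable.

A *symplectic space* [Be] is a normal complex space $X$ of pure dimension $2n$ whose regular locus $X_0$ carries a holomorphic symplectic form that extends holomorphically to a resolution. By normality $\mathcal O=\mathcal O_X$ is a sheaf of Poisson algebras. Write $j:X_0\to X$ for the inclusion and $U_0=U\cap X_0$ for $U\subset X$ open.

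A *DQ-algebra* on $X$ is a sheaf $\mathcal A$ of $R$-algebras without $t$-torsion such that:

- $\mathcal A=\varprojlim\mathcal A_k$, where $\mathcal A_k=\mathcal A/t^k\mathcal A$;
- $\mathcal A_1\cong\mathcal O$;
- on $X_0$ it is locally isomorphic to a bidifferential star product for which $t^{-1}[\ ,\ ]$ induces the Poisson bracket.

The isomorphism $\mathcal A_1\cong\mathcal O$ is unique, because $\mathbb C$-algebra automorphisms of the sheaf $\mathcal O$ preserve values of functions. Let $\sigma:\mathcal A\to\mathcal O$ be the reduction map.

A *DQ-algebroid* is an $R$-linear stack locally equivalent to the algebroid $\mathcal A^+$ of a DQ-algebra. For smooth $X$ these are the notions of [KS, BR]. DQ-algebroids, equivalences and invertible 2-morphisms form a 2-stack $\mathsf{DQ}$. The *classical limit* $\operatorname{gr}\mathcal C$ is the $\mathcal O^\times$-gerbe obtained by reducing the isomorphisms of $\mathcal C$ modulo $t$.

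### Previous results

- **Smooth spaces.** Existence goes back to Kashiwara [Kas], Kontsevich [Ko] and Polesello–Schapira [PS], and classification to Polesello [Po] and Bressler–Gorokhovsky–Nest–Tsygan [BGNT1]. Bressler and Rojas [BR, §7] construct a canonical quantization and identify $\mathsf{DQ}$ with the 2-stack of $R^\times$-gerbes. They also treat $C^\infty$ and mixed structures, which I do not consider.
- **Local complete intersections.** Singular Poisson algebras need not be quantizable [Ma]. Pridham [Pri] quantizes Poisson structures on local complete intersections, and more generally on derived stacks with perfect cotangent complex. For symplectic spaces the first condition is restrictive. For instance, it excludes all isolated singularities of dimension at least four [Be, §1].
- **Cones.** Losev [Lo] classifies the filtered quantizations of conical affine symplectic singularities, building on Namikawa's theory of Poisson deformations [Na]. By the recent proof of Kaledin's conjecture [XZG], every algebraic symplectic singularity is formally conical. Together these results quantize the formal neighbourhood of each point, but do not glue the quantizations.

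To my knowledge, neither existence nor classification was known for a general symplectic space, even a projective one.

### The invariants

We use the following structure theorem. See [Be], [Kal] and [Na, Lemma 1.3], and [BL, §3] for the analytic category.

**(G)** *The space $X$ has rational singularities, so it is Cohen–Macaulay. There is a closed analytic set $Z\subset X_{\rm sing}$ of codimension at least $4$ in $X$ such that every point of $\Sigma=X_{\rm sing}\setminus Z$ has a neighbourhood Poisson isomorphic to $B\times D/\Gamma$. Here $B\subset\mathbb C^{2n-2}$ is a ball, $D\subset\mathbb C^2$ is a ball about $0$, the symplectic forms are standard, and $\Gamma\subset SU(2)$ is finite and nontrivial.*

Call such neighbourhoods *standard*, and put $X_1=X\setminus Z$. Repeatedly blowing up the reduced singular locus gives the minimal resolution of $X_1$. The dual graph of its fibre over $x\in\Sigma$ is an ADE diagram $\Delta_x$.

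For an ADE diagram $\Delta$ with $r$ vertices, let $\mathfrak h$ be the complex span of the simple roots and $W$ the Weyl group. Let
$$J(\Delta)=\{\mathbb C\text{-algebra maps }a:\mathbb C[\mathfrak h]^W\to R\text{ that reduce mod }t\text{ to evaluation at }0\}.$$
This is the set of arcs in $\mathfrak h/W$ centred at $0$. Basic invariants identify it with $(tR)^r$.

The sets $J(\Delta_x)$ form a locally constant sheaf on $\Sigma$. Let $\mathcal J$ be its direct image on $X$. The group $\operatorname{Aut}\Delta$ acts linearly on suitable basic invariants. Inspection of the types $A$, $D$, $E_6$ shows that the fixed space of a subgroup has dimension equal to its number of orbits on vertices. Hence
$$\mathcal J(X)\cong\prod_\nu (tR)^{m_\nu}.$$
Here $\nu$ runs over the components of $\Sigma$, and $m_\nu$ is the number of monodromy orbits on the vertices of the corresponding diagram.

The other invariant is governed by the complex
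$$P=\operatorname{Cone}\big(\mathbb Z(1)_X\to \mathrm Rj_*R\big).$$
It gives an exact sequence
$$H^2(X,\mathbb Z(1))\to H^2(X_0,\mathbb C)[[t]]\to H^2(X,P)\to H^3(X,\mathbb Z(1))\to H^3(X_0,\mathbb C).$$

We regard 2-groupoids as spaces. For a bounded below complex of abelian sheaves $K$, let $\langle K\rangle$ be the sheaf of pointed spaces given by the Dold–Kan construction on $\tau_{\le0}\mathrm R\Gamma(U,K)$. Thus $\pi_i\langle K\rangle(U)=H^{-i}(U,K)$, and $\langle A[2]\rangle$ is the 2-stack of $A$-gerbes. This construction preserves homotopy fibre products.

### New results

Let $X$ be any symplectic space.

**Theorem A (classification).** *There is a canonical equivalence of 2-stacks*
$$(\operatorname{per},\operatorname{typ}):\mathsf{DQ}\xrightarrow{\ \sim\ }\langle P[2]\rangle\times\mathcal J .$$
*In particular, the equivalence classes of DQ-algebroids on $X$ are in bijection with*
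$$H^2(X,P)\times\mathcal J(X).$$
*Germs of DQ-algebras at $x$ are classified by $(\mathrm R^2j_*R)_x\times\mathcal J_x$.*

**Theorem B (canonical quantization).** *Let $\mathcal C_{\rm can}$ correspond to the base point of $\langle P[2]\rangle$ and the zero arc. It extends the canonical quantization of $X_0$, and its classical limit is trivial on all of $X$. Thus it quantizes $\mathcal O_X$, and every $\mathbb C^\times$-gerbe $\mathcal G$ on $X$ has the canonical quantization $\mathcal G\otimes\mathcal C_{\rm can}$.*

**Theorem C (sheaves of algebras).**

1. *If $H^1(X,\mathcal O)=H^2(X,\mathcal O)=0$, for example if $X$ is Stein, then isomorphism classes of DQ-algebras on $X$ are in bijection with $H^2(X_0,\mathbb C)[[t]]\times\mathcal J(X)$.*
2. *If $H^2(X,\mathbb C)\to H^2(X,\mathcal O)$ is onto, for example if $X$ is compact Kähler, then $X$ carries a DQ-algebra.*

For smooth $X$ we have $P=R^\times$ and $\mathcal J$ is a point, so Theorems A and B reduce to the holomorphic case of [BR]. In general $\mathsf{DQ}$ is not a 2-gerbe. By Theorem A it is one exactly when $\Sigma=\emptyset$ and $\mathrm R^2j_*\mathbb C=0$.

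For a K3 surface with ADE singularities of total rank $m$, the set of classes is $H^2(X,R^\times)\times(tR)^m$. For the closure of the minimal nilpotent orbit of $\mathfrak{sl}_3$ it is $R$, although $H^2(X,R^\times)=0$.

Several ideas are borrowed. The reduction to $X_1$ by depth, and a local system with fibre $\mathfrak h/W$, occur in Namikawa's commutative theory [Na]. The local models come from Premet's algebras [Pre]. The difference gerbe is that of [De, BR]. The hypothesis in Theorem C(2) is modelled on [BK]. Existence on the manifold $X_0$ is used as an input.

## 2. Preliminaries

We use two further known facts.

**(D)** (Scheja [Sch].) On a Cohen–Macaulay space, $\mathcal H^q_Z(\mathcal O)=0$ for $q<\operatorname{codim}Z$. In our case this holds for $q\le3$. So $H^1(U\setminus Z,\mathcal O)=H^2(U\setminus Z,\mathcal O)=0$ for $U$ Stein.

**(Q)** ([BR, §§2–3].) On a symplectic manifold every DQ-algebra is locally isomorphic to the Moyal algebra and has centre $R$. Every automorphism is locally of the form $\exp(\operatorname{ad}h)$ with $h\in\mathcal A$, and is locally inner.

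**Lemma 2.1.** *We have $j_*R=R$. Every point has a basis of neighbourhoods $U$ with $H^1(U_0,R)=0$. On $X_1$ we also have $\mathrm R^2j_*R=0$.*

*Proof.* The first claim follows from normality. If $U$ is standard, then $U_0\simeq S^3/\Gamma$ is a rational homology sphere. This proves the other claims on $X_1$.

At a point of $Z$, take $U$ to be the intersection of $X$ with a small ball in a local embedding. It is Stein. By the local conic structure, $U$ is contractible and $U\setminus Z$ has finite homotopy type. By normality, every unit on $U\setminus Z$ extends to a unit on $U$, and so has a logarithm. The exponential sequence and (D) give $H^1(U\setminus Z,\mathbb Z)=0$. Hence $H^1(U\setminus Z,R)=0$. Since $\mathrm R^1j_*R=0$ on $X_1$, this group equals $H^1(U_0,R)$. ∎

**Lemma 2.2.**

1. *For a DQ-algebra, $\mathcal A_k(U)=\mathcal A_k(U_0)$ and $\mathcal A(U)=\mathcal A(U_0)$. If $U$ is Stein, then $\mathcal A(U)\to\mathcal A_k(U)$ is onto.*
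2. *Let $(\mathcal B_k)$ be a tower of sheaves of $R/t^k$-algebras with $\mathcal B_1=\mathcal O$ and exact sequences $0\to\mathcal B_m\xrightarrow{t^k}\mathcal B_{m+k}\to\mathcal B_k\to0$. Then $\mathcal B=\varprojlim\mathcal B_k$ has no $t$-torsion and $\mathcal B/t^k\mathcal B=\mathcal B_k$.*
3. *Restriction is an equivalence from DQ-algebras on $U$ to DQ-algebras on $U\setminus Z$.*
4. *A DQ-algebra has centre $R$, and its automorphisms are locally inner.*

*Proof.* (1) Use induction on the sequences $0\to\mathcal O\to\mathcal A_{k+1}\to\mathcal A_k\to0$, together with normality and Cartan's Theorem B. Then pass to the limit.

(2) The limit over $m$ gives an exact sequence $0\to\mathcal B\xrightarrow{t^k}\mathcal B\to\mathcal B_k$. The last map is onto over Stein open sets, as in (1).

(3) Let $i:U\setminus Z\to U$ be the inclusion and $\mathcal A$ a DQ-algebra on $U\setminus Z$. By (D) and induction, $\mathrm R^1i_*\mathcal A_m=0$. So (2) applies to the tower $i_*\mathcal A_k$, and $i_*\mathcal A$ is a DQ-algebra. By (1), $i_*$ is inverse to restriction.

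(4) The claim about the centre follows from (1), (Q) and $j_*R=R$. Let $\phi$ be an automorphism over an open set $U$ with $H^1(U_0,R)=0$. On $U_0$, the units $u$ with $\phi=\operatorname{Ad}u$ form an $R^\times$-torsor. The map $\sigma$ trivializes the associated $\mathcal O^\times$-torsor. Hence the class of the $R^\times$-torsor has zero image in $H^2(U_0,\mathbb Z(1))$, so it comes from $H^1(U_0,R)=0$. Thus $\phi=\operatorname{Ad}u$ for some $u\in\mathcal A(U_0)^\times=\mathcal A(U)^\times$. ∎

**Lemma 2.3.** *Let $\mathcal C$ be a DQ-algebroid on an open set $Y$, and $\ell$ a global object of $\operatorname{gr}\mathcal C$.*

1. *If $H^1(Y,\mathcal O)=0$, any two lifts of $\ell$ to objects of $\mathcal C(Y)$ are isomorphic as lifts.*
2. *If $H^2(Y,\mathcal O)=0$, a lift exists.*
3. *If $H^2(Y,\mathbb C)\to H^2(Y,\mathcal O)$ is onto, then $Y$ carries a DQ-algebra.*

*Proof.* (1) The isomorphisms between two lifts form a torsor under $1+t\mathcal A$, where $\mathcal A$ is the endomorphism algebra of one of them. This group is complete for the filtration $1+t^k\mathcal A$, whose quotients are $\mathcal O$. So a section can be constructed order by order.

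(2), (3) Choose a cover by Stein open sets on which lifts $L_\alpha$ exist. It is a Leray cover for $\mathcal O$. Take it to refine the star cover of a triangulation, so that every class in $H^2(Y,\mathbb C)$ is represented on it. By (1) we can choose isomorphisms of lifts $g_{\alpha\beta}:L_\beta\to L_\alpha$. Put $u_{\alpha\beta\gamma}=g_{\alpha\beta}g_{\beta\gamma}g_{\alpha\gamma}^{-1}$.

Suppose that $u=c(1+t^kw)$, where $c$ is a 2-cocycle with values in $1+tR$. This holds for $k=1$ with $c=1$. Associativity shows that $\sigma(w)$ is a 2-cocycle. Write $\sigma(w)=c'+\check\delta b$, where $c'$ is a cocycle with values in $\mathbb C$. In case (2), take $c'=0$. Lift $b$ to $\hat b$ by Lemma 2.2(1). Replace $g$ by $(1-t^k\hat b)g$ and $c$ by $c\exp(t^kc')$. This increases $k$ by one.

In the limit $u=c$. In case (2) we have $c=1$, so the $L_\alpha$ glue. In case (3) $c$ is central, so their endomorphism algebras glue. ∎

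**Lemma 2.4.** *Let $\star,\star'$ be star products on an open set $V\subset\mathbb C^m$ with coordinates $y_i$. Let $\hat y_i,\hat y_i'\in\mathcal O(V)[[t]]$ be lifts of $y_i$. Denote the ordered monomials for the two products by $\hat y^\alpha$ and $\hat y'^\alpha$. There is a series of differential operators $T=1+tT_1+\cdots$ with $T(\hat y^\alpha)=\hat y'^\alpha$. It is an isomorphism of sheaves of algebras in each of the following cases.*

1. *$[\hat y_i,\hat y_l]_\star=[\hat y_i',\hat y_l']_{\star'}\in\mathbb Ct$ for all $i,l$.*
2. *The products have polynomial coefficients, $\hat y_i=y_i$, and $\hat y_i'=\phi(y_i)$ for an $R$-algebra isomorphism $\phi:(\mathbb C[y][[t]],\star)\to(\mathbb C[y][[t]],\star')$. In this case $T$ extends $\phi$.*

*Proof.* Solve $\partial_sE_i=\hat y_i\star E_i$ with $E_i(0)=1$. The substitution $E_i=e^{sy_i}Q$ gives $\partial_sQ=tL(s)Q$. Each $t$-coefficient of $L(s)$ is a differential operator that is polynomial in $s$. So each $t$-coefficient of $Q$ is polynomial in $s$. Therefore
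$$E_1(s_1)\star\cdots\star E_m(s_m)=e^{s\cdot y}\Big(1+\sum_{k\ge1}t^kp_k(y,s)\Big),\qquad p_k\in\mathcal O(V)[s].$$
Comparing Taylor coefficients in $s$ shows that $S=1+\sum t^kp_k(y,\partial_y)$ sends $y^\alpha$ to $\hat y^\alpha$. Define $S'$ likewise and put $T=S'S^{-1}$.

In case (1), the commutation relations show that $T$ is multiplicative on ordered monomials. In case (2), the ordered monomials topologically span $\mathbb C[y][[t]]$, so $T=\phi$ there. In both cases $T(SF\star SG)-S'F\star'S'G$ is a series of bidifferential operators vanishing on polynomials. Hence it is zero. ∎

## 3. Local models

Let $\mathfrak g$ be the simple Lie algebra of type $\Delta$, identified with $\mathfrak g^*$ by an invariant form. Let $(e,h,f)$ be a subregular $\mathfrak{sl}_2$-triple, which is zero in type $A_1$. Let $\mathcal S=e+\ker\operatorname{ad}f$ be the Slodowy slice with its Kazhdan grading. Let
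$$\chi=(\chi_1,\dots,\chi_r):\mathcal S\to\mathfrak h/W$$
be the adjoint quotient. We choose the basic invariants $\chi_i$ homogeneous, of degrees $d_i$, and spanning an $\operatorname{Aut}\Delta$-stable space. Let $C\subset\operatorname{Aut}\mathfrak g$ be the group fixing $e,h,f$. The following facts are known.

**(S1)** (Brieskorn–Slodowy [Sl, §§7–8].) The map $\chi$ is flat. The fibre $S=\chi^{-1}(0)$ is isomorphic to $\mathbb C^2/\Gamma$ as a graded scheme. The family is semiuniversal: the constants map bijectively,
$$\mathbb C^r\xrightarrow{\ \sim\ }T^1_{S,e}=\operatorname{coker}\big(d\chi:T_{\mathcal S}\otimes\mathcal O_{S,e}\to\mathcal O_{S,e}^{\,r}\big).$$

**(S2)** ([Sl, §6].) The Springer resolution restricts to the minimal resolution of $S$, and its exceptional curves are canonically labelled by the simple roots. So $C$ acts on these curves, as well as on $\mathfrak h/W$, through $C\to\operatorname{Out}\mathfrak g=\operatorname{Aut}\Delta$. This homomorphism is onto, since all subregular triples are conjugate.

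**(S3)** ([Pre]; [GG], with isotropic subspace $0$.) The slice has a Poisson bracket of degree $-2$, and $S\setminus\{e\}$ is a symplectic leaf. The finite W-algebra $\mathsf H$ is a filtered algebra with a $C$-action, and $\operatorname{gr}\mathsf H=\mathbb C[\mathcal S]$ equivariantly as graded Poisson algebras. The Harish-Chandra isomorphism gives an equivariant map from $\mathbb C[\mathfrak h]^W$ to the centre of $\mathsf H$. It sends $\chi_i$ to an element $\zeta_i\in F_{2d_i}\mathsf H$ with symbol $\chi_i$.

The symplectic forms of $S$ and of $\mathbb C^2/\Gamma$ both have weight $2$, so their ratio is constant. After rescaling, we identify $S=\mathbb C^2/\Gamma$ as graded Poisson varieties. Put
$$M=\mathbb C^{2n-2}\times S\ \subset\ N=\mathbb C^{2n-2}\times\mathcal S .$$

The central involution $\epsilon=\exp(\pi i\operatorname{ad}h)\in C$ acts on $\operatorname{gr}_k\mathsf H$ by $(-1)^k$. Hence
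$$\mathsf H_t=\bigoplus_k\hbar^k\{w\in F_k\mathsf H:\epsilon w=(-1)^kw\},\qquad t=\hbar^2,$$
is a flat graded $\mathbb C[t]$-algebra quantizing $\mathbb C[\mathcal S]$. It contains the central lifts $z_i=\hbar^{2d_i}\zeta_i$ of the $\chi_i$.

The $t$-adic completion of $\mathsf H_t$ is isomorphic to a star product with polynomial coefficients. Indeed, for a polynomial ring the inclusion of polydifferential cochains in Hochschild cochains is a quasi-isomorphism of dg Lie algebras, by the Hochschild–Kostant–Rosenberg theorem. Tensor this star product with the Moyal product on $\mathbb C^{2n-2}$ and apply it to holomorphic functions. This gives a sheaf $\mathcal W=(\mathcal O_N[[t]],\star)$ in which the $z_i$ are central.

The following symmetries lift to $\mathcal W$:

- translations of $\mathbb C^{2n-2}$;
- the group $C$;
- the scalings $\lambda\in\mathbb C^\times$, with weight $1$ on $\mathbb C^{2n-2}$, the Kazhdan weights on $\mathcal S$, and weight $2$ on $t$.

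Each of these acts on $\mathbb C[N][[t]]$. After undoing the underlying affine substitution of $N$ and $t$, Lemma 2.4(2) shows that it extends to $\mathcal W$.

For $a=(a_1,\dots,a_r)\in J(\Delta)$, define
$$\mathcal M^a_k=\mathcal W/(t^k,\ z_1-a_1,\dots,z_r-a_r),\qquad\mathcal M^a=\varprojlim\mathcal M_k^a .$$

**Proposition 3.1.** *The sheaf $\mathcal M^a$ is a DQ-algebra on $M$.*

*Proof.* The Koszul complex of the $\chi_i$ on $\mathcal O_N$ resolves $\mathcal O_M$. By induction on $k$, the Koszul complex of the $z_i-a_i$ on $\mathcal W/t^k$ resolves $\mathcal M_k^a$. The short exact sequences of these complexes give the hypothesis of Lemma 2.2(2). It remains to examine $\mathcal M^a$ near a smooth point of $M$.

Near such a point, $\chi$ is a submersion with symplectic fibres. So $N$ has coordinates $(y_1,\dots,y_{2n},w_1,\dots,w_r)$ with $w_i=\chi_i$ and with $\{y_\mu,y_\nu\}=\omega_{\mu\nu}$ the standard constant matrix. Put $X_\mu=\{y_\mu,\cdot\}$. Suppose that lifts $\hat y_\mu$ satisfy
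$$t^{-1}[\hat y_\mu,\hat y_\nu]\equiv\omega_{\mu\nu}+t^kc_{\mu\nu}\pmod{t^{k+1}},\qquad k\ge1 .$$
The Jacobi identity gives $X_\lambda c_{\mu\nu}+X_\mu c_{\nu\lambda}+X_\nu c_{\lambda\mu}=0$. By the Poincaré lemma with parameters, $c_{\mu\nu}=X_\mu b_\nu-X_\nu b_\mu$ on a fixed polydisc. Replacing $\hat y_\mu$ by $\hat y_\mu-t^kb_\mu$ increases $k$. In the limit, $[\hat y_\mu,\hat y_\nu]=t\omega_{\mu\nu}$.

Lemma 2.4(1) now gives a local isomorphism
$$\mathcal W\cong(\text{Moyal product in }y,\text{ with parameters }w),\qquad z_i\mapsto w_i. \tag{3.1}$$
The Taylor substitution $w=a(t)$ maps $\mathcal M^a$ to the Moyal algebra in $y$. This map is an isomorphism modulo $t$, hence an isomorphism. ∎

## 4. Classification near a codimension two singularity

**Proposition 4.1.** *Let $U=B\times D/\Gamma\subset M$ be standard. Every DQ-algebra on $U$ is isomorphic to $\mathcal M^a|_U$ for exactly one $a\in J(\Delta)$.*

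We compare algebras order by order on $U_0$. The obstructions will lie in a space of dimension at most $r$, and the models will realize all of them.

Since $H^1(U_0,\mathbb C)=H^2(U_0,\mathbb C)=0$, we identify $H^1(U_0,\mathcal O/\mathbb C)$ with $H^1(U_0,\mathcal O)$. Put
$$K=\{\xi\in H^1(U_0,\mathcal O):\ \{\xi,f\}=0\text{ in }H^1(U_0,\mathcal O)\text{ for all }f\in\mathcal O(U)\}.$$

**Lemma 4.2.** *We have $\dim K\le r$. The only element of $K$ fixed by all scalings with $|\lambda|=1$ is $0$.*

*Proof.* Let $u,v$ be the coordinates on $D$. We have $H^1(U_0,\mathcal O)=H^1(B\times(D\setminus0),\mathcal O)^\Gamma$. Use the Stein cover $\{u\ne0\},\{v\ne0\}$. A class $\xi$ is represented by a Laurent series $\sum c_{pq}u^pv^q$ with $c_{pq}\in\mathcal O(B)$. It vanishes if and only if $c_{pq}=0$ for all $p,q<0$.

Let $\xi\in K$. Brackets with the coordinates of $B$ show that the $c_{pq}$ with $p,q<0$ are constant. Scaling multiplies them by $\lambda^{p+q}$, and $p+q\ne0$. This proves the second claim.

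The residue $\operatorname{Res}\xi=c_{-1,-1}$ is $SU(2)$-invariant. Indeed, in Dolbeault terms it is a constant multiple of $\int_{S^3}\xi\wedge du\wedge dv$. So $\tau_\xi(g)=\operatorname{Res}(g\xi)$ is a $\Gamma$-invariant functional on $\mathbb C[u,v]$. Its restriction to $A=\mathbb C[u,v]^\Gamma$ therefore determines $\xi$. For $f,g\in A$,
$$\tau_\xi(\{f,g\})=\operatorname{Res}(g\{\xi,f\})-\operatorname{Res}\{g\xi,f\}=0 .$$
The first term vanishes because $\xi\in K$. The second vanishes because $\{\eta,f\}=\partial_u(\eta\,\partial_vf)-\partial_v(\eta\,\partial_uf)$.

Thus $K$ embeds in the dual of $A/\{A,A\}$. By Alev and Lambre [AL], the dimension of this quotient is the Milnor number, which is $r$. ∎

Let $\mathcal A,\mathcal B$ be DQ-algebras on $U$ and let $k\ge1$. A *$k$-isomorphism* is an isomorphism $\phi:\mathcal A_k\to\mathcal B_k$ on $U_0$ that lifts, locally on $U_0$, to isomorphisms $\phi_\alpha:\mathcal A\to\mathcal B$. By (Q), the identity of $\mathcal O$ is a 1-isomorphism.

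On $U_0$, nondegeneracy of the bracket gives
$$\operatorname{ad}h\equiv0\pmod{t^k}\iff h\in R+t^{k-1}\mathcal A. \tag{4.1}$$
By (Q) and (4.1),
$$\phi_\beta^{-1}\phi_\alpha\equiv1+t^k\{h_{\alpha\beta},\sigma(\cdot)\}\pmod{t^{k+1}}$$
for a cocycle $h_{\alpha\beta}$ with values in $\mathcal O/\mathbb C$. Denote its class by $o(\phi)\in H^1(U_0,\mathcal O)$. This class is additive under composition. It vanishes exactly when $\phi$ lifts to a $(k+1)$-isomorphism.

**Lemma 4.3.**

1. *For every $k$-isomorphism $\phi$, we have $o(\phi)\in K$.*
2. *If $\mathcal A=\mathcal B$, then $o(\phi)=0$.*
3. *There is a linear isomorphism $\kappa:\mathbb C^r\to K$ with the following property. If $a'\equiv a+t^kb\pmod{t^{k+1}}$ with $b\in\mathbb C^r$, then the identity $\iota:\mathcal M_k^a\to\mathcal M_k^{a'}$ is a $k$-isomorphism and $o(\iota)=\kappa(b)$.*

*Proof.* (1) By Lemma 2.2(1), any $f\in\mathcal O(U)$ lifts to $\hat f\in\mathcal A(U)$, and $\phi(\hat f)\in\mathcal B_k(U_0)$ lifts to some $g\in\mathcal B(U)$. Write $\phi_\alpha(\hat f)=g+t^kg_\alpha$. Then $\{h_{\alpha\beta},f\}=\sigma(g_\alpha)-\sigma(g_\beta)$, which is a coboundary.

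(2) Write $\phi_\alpha=\exp(\operatorname{ad}h_\alpha)$. Take logarithms and use (4.1). The images of the $h_\alpha$ in $\mathcal A_{k-1}$ then differ by a cocycle with values in $R/t^{k-1}$. Since $H^1(U_0,\mathbb C)=0$, they glue after adding constants. By Lemma 2.2(1), the glued section lifts to $h\in\mathcal A(U)$. Then $\exp(\operatorname{ad}h)$ is a global lift of $\phi$.

(3) Cover $U_0$ by charts (3.1). In the chart $\alpha$, the automorphism $\exp\big(\sum(a_i-a_i')\partial/\partial w_i\big)$ of $\mathcal W$ sends $z_i-a_i$ to $z_i-a_i'$. So it induces a lift $\phi_\alpha$ of $\iota$. Modulo $t^{k+1}$ this automorphism equals $1-t^k\partial_\alpha$, where $\partial_\alpha=\sum b_i\,\partial/\partial w_i$.

Hence $o(\iota)$ is represented by the cocycle of locally Hamiltonian vector fields $(\partial_\beta-\partial_\alpha)|_M$. This cocycle is linear in $b$ and independent of $a$ and $k$. Call its class $\kappa(b)$. It lies in $K$ by (1).

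Suppose that $\kappa(b)=0$. After subtracting vector fields tangent to $M$, the $\partial_\alpha|_M$ glue to a section $V$ of $T_N|_{U_0}$ with $V(\chi_i)=b_i$. By normality, $V$ extends to $U$. Restricting to a transversal slice shows that $b$ has zero image in $T^1_{S,e}$. So $b=0$ by (S1). Thus $\kappa$ is injective, and by Lemma 4.2 it is bijective. ∎

*Proof of Proposition 4.1.* Let $\mathcal A$ be a DQ-algebra on $U$. Start with $a^{(1)}=0$ and the 1-isomorphism $\phi_1:\mathcal A_1\to\mathcal M^0_1$.

Suppose given a $k$-isomorphism $\phi_k$ from $\mathcal A$ to $\mathcal M^{a^{(k)}}$. Choose $b$ with $\kappa(b)=-o(\phi_k)$ and put $a^{(k+1)}=a^{(k)}+t^kb$. Then $o(\iota\phi_k)=0$, so $\iota\phi_k$ lifts to a $(k+1)$-isomorphism $\phi_{k+1}$. In the limit we obtain an isomorphism $\mathcal A\cong\mathcal M^a$ on $U_0$. It extends to $U$ by Lemma 2.2(1).

For uniqueness, suppose that $\psi:\mathcal M^{a'}\to\mathcal M^a$ is an isomorphism and $a'\ne a$. Write $a'-a=t^kb+\cdots$ with $b\ne0$. Lemma 4.3 gives $0=o(\psi\iota)=o(\iota)=\kappa(b)$, a contradiction. ∎

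## 5. Independence of the chart

Let $G$ be the group of germs of Poisson automorphisms of $(M,0)$. It acts on the dual graph of the exceptional fibre, which gives a homomorphism $\delta:G\to\operatorname{Aut}\Delta$. By Proposition 4.1 it also acts on $J(\Delta)$, by the rule $g_*\mathcal M^a\cong\mathcal M^{g\cdot a}$.

**Proposition 5.1.** *For all $g\in G$ and $a\in J(\Delta)$, we have $g\cdot a=\delta(g)a$.*

*Proof.* Consider Hamiltonians $f_s$, holomorphic on the product of $\{|s|<2\}$ with a neighbourhood of $0$ in $M$, whose vector fields vanish at $0$. Let $G^0\subset G$ be the subgroup generated by the time-one maps of their flows. The flows lift to the minimal resolution, so $G^0\subset\ker\delta$ by continuity.

*Step 1: $G^0$ acts trivially on $J(\Delta)$.* We solve the Heisenberg equation, as in [Fe]. Extend $f_s$ holomorphically to $N$. The Hamiltonian vector field $V_s$ of the extension is tangent to $M$ and restricts to the given field. Its flow $g_s$ is defined near $0$ for $0\le s\le1$.

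Order by order in $t$, the equation
$$\partial_sY_s=-t^{-1}[f_s,Y_s]_\star$$
is an inhomogeneous transport equation for $\partial_s+V_s$. So each section $Y_0$ of $\mathcal W$ on a small open set $\Omega$ gives a unique solution $Y_s$ on $g_s(\Omega)$. The equation can also be solved backwards.

Products of solutions are solutions, and the $z_i$ are stationary solutions. Hence $Y_0\mapsto Y_1$ is an isomorphism $g_{1*}\mathcal W\to\mathcal W$ fixing each $z_i$. It descends to an isomorphism $g_{1*}\mathcal M^a\cong\mathcal M^a$.

*Step 2: $[G:G^0]\le|\operatorname{Aut}\Delta|$.* The universal cover of $U_0$ is $B\times(D\setminus0)$. By Hartogs' theorem, each $g\in G$ therefore lifts to a symplectic automorphism $\tilde g$ of $(\mathbb C^{2n},0)$ normalizing $\Gamma$. Let $L$ be its linear part.

Differentiating the relations $\tilde g\gamma\tilde g^{-1}\in\Gamma$ shows that $L$ normalizes $\Gamma$ and that $\psi=L^{-1}\tilde g$ commutes with $\Gamma$. The maps $\psi_s(x)=s^{-1}\psi(sx)$ form a holomorphic family of equivariant symplectic germs with $\psi_0=\mathrm{id}$ and $\psi_1=\psi$. The generating Hamiltonians, normalized to vanish at $0$, are $\Gamma$-invariant. So $\psi$ defines an element of $G^0$.

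The map $L$ preserves the fixed space of $\Gamma$ and its symplectic complement. Hence $L\in Sp_{2n-2}\times N_\Gamma$, where $N_\Gamma$ is the normalizer of $\Gamma$ in $SL_2(\mathbb C)$. The identity component of this product is generated by flows of invariant quadratic Hamiltonians, so it maps into $G^0$. Therefore $[G:G^0]\le|\pi_0(N_\Gamma/\Gamma)|$. The normalizers are classical:

| $\Delta$ | $N_\Gamma$ | order of $\pi_0(N_\Gamma/\Gamma)$ |
|---|---|---|
| $A_1$ | $SL_2$ | 1 |
| $A_r$, $r\ge2$ | normalizer of a maximal torus | 2 |
| $D_4$ | binary octahedral | 6 |
| $D_r$, $r\ge5$ | binary dihedral of twice the order | 2 |
| $E_6$ | binary octahedral | 2 |
| $E_7$, $E_8$ | $\Gamma$ | 1 |

In each case the last entry is $|\operatorname{Aut}\Delta|$.

*Step 3.* By (S2), the image of $C$ in $G$ maps onto $\operatorname{Aut}\Delta$. Since $G^0\subset\ker\delta$, Step 2 shows that this image meets every coset of $G^0$. The formula holds for $C$, by (S2) and the equivariance of the $z_i$. It holds for $G^0$ by Step 1. Hence it holds for $G$. ∎

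Translations of $\mathbb C^{2n-2}$ preserve each $\mathcal M^a$. So Propositions 4.1 and 5.1 give a bijection
$$\{\text{germs of DQ-algebras at }x\}/\!\cong\ \xrightarrow{\ \sim\ }\ J(\Delta_x),\qquad x\in\Sigma, \tag{5.1}$$
that does not depend on the chart. For a fixed DQ-algebra the resulting arc is locally constant in $x$, by Proposition 4.1. Applying this to endomorphism algebras of local objects defines $\operatorname{typ}:\mathsf{DQ}\to\mathcal J$.

## 6. The period morphism

### The base point on the regular locus

We recall the quasi-classical limit of [BGNT2] in the form we need. Let $\mathcal A$ be a DQ-algebra on a symplectic manifold. The bracket $t^{-1}[\ ,\ ]$ descends to $\mathcal A_2$. Call a $\mathbb C$-linear section $s:\mathcal O\to\mathcal A_2$ of $\sigma$ a *Weyl section* if
$$s(f)s(g)=s(fg)+\tfrac t2\{f,g\},\qquad t^{-1}[s(f),s(g)]=s(\{f,g\}).$$

Weyl sections exist for the Moyal product, so they exist locally. If $s$ is one, then $s+tV$ is another exactly when $V$ is a derivation of both the product and the bracket. Such a $V$ is a locally Hamiltonian vector field. Hence Weyl sections form a torsor $\mathcal T(\mathcal A)$ under $\mathcal O/\mathbb C=\mathcal O^\times/\mathbb C^\times$. Conjugation by a unit $u$ acts by
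$$s\mapsto s+t\{\log\sigma(u),\cdot\}. \tag{6.1}$$

For a DQ-algebroid $\mathcal C$, consider pairs $(L,s)$, where $L$ is a local object and $s$ is a Weyl section of its endomorphism algebra. As morphisms take the isomorphisms in $\operatorname{gr}\mathcal C$ that preserve $s$. By (6.1), the associated stack is a $\mathbb C^\times$-gerbe $\operatorname{fl}\mathcal C$, and it maps to $\operatorname{gr}\mathcal C$.

Let $\mathcal C_0$ be the canonical quantization of $X_0$ [BR, §7]. Its quasi-classical limit is trivialized, so $\operatorname{fl}\mathcal C_0$ comes with a global object. Let $\ell_0$ be the image of this object in $\operatorname{gr}\mathcal C_0$. Nothing else about $\mathcal C_0$ is used. Any DQ-algebroid on $X_0$ acquires such a trivialization after twisting by the inverse of its gerbe $\operatorname{fl}$.

### Definition of the period

Let $\beta$ denote the Bockstein map of the exponential sequence of $R$ or of $\mathcal O$. The map $R\to\mathcal O$, $t\mapsto0$, is compatible with the two sequences. The definition of $P$ gives a homotopy fibre product
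$$\langle P[2]\rangle(U)=\langle\mathbb Z(1)[3]\rangle(U)\times_{\langle\mathbb Z(1)[3]\rangle(U_0)}\langle R^\times[2]\rangle(U_0). \tag{6.2}$$

Let $\mathcal C\in\mathsf{DQ}(U)$. By (Q), the local equivalences $F:\mathcal C_0\to\mathcal C$ on $U_0$ form an $R^\times$-gerbe $\mathcal E(\mathcal C)$. The functor $F\mapsto F(\ell_0)$ identifies the $\mathcal O^\times$-gerbe induced by $\mathcal E(\mathcal C)$ with $\operatorname{gr}\mathcal C|_{U_0}$. It therefore identifies $\beta\mathcal E(\mathcal C)$ with $\beta\operatorname{gr}\mathcal C|_{U_0}$. Define
$$\operatorname{per}(\mathcal C)=\big(\beta\operatorname{gr}\mathcal C,\ \mathcal E(\mathcal C),\ \text{this identification}\big).$$
All three entries are functorial in $\mathcal C$ and $U$. So this is a morphism $\mathsf{DQ}\to\langle P[2]\rangle$.

## 7. Proofs of the theorems

### Theorem A and Theorem C(1)

Put $\Phi=(\operatorname{per},\operatorname{typ})$. A morphism of 2-stacks in 2-groupoids is an equivalence if it induces isomorphisms on the sheaf $\pi_0$ and on the sheaves $\pi_1,\pi_2$ at all local base points [Lu, §6.5]. By Lemma 2.1,
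$$\mathcal H^0(P)=R^\times,\qquad\mathcal H^1(P)=0,\qquad\mathcal H^2(P)=\mathrm R^2j_*R,$$
and $P$ has no cohomology in negative degrees.

*Step 1: $\pi_1$ and $\pi_2$.* An autoequivalence of $\mathcal A^+$ is locally induced by an automorphism of $\mathcal A$. By Lemma 2.2(4), it is locally isomorphic to the identity. So the sheaf $\pi_1$ is trivial on both sides.

By the same lemma, the sheaf $\pi_2$ of $\mathsf{DQ}$ is $R^\times$. The induced map $R^\times\to\mathcal H^0(P)=R^\times$ is the identity on $X_0$, by the definition of the band of $\mathcal E$. Hence it is the identity everywhere.

It remains to prove that for each $x$ the map
$$\{\text{germs of DQ-algebras at }x\}/\!\cong\ \longrightarrow(\mathrm R^2j_*R)_x\times\mathcal J_x \tag{7.1}$$
is bijective.

*Step 2: points of $X_1$.* For $x\in X_0$ both sides are points. For $x\in\Sigma$ the claim follows from (5.1) and Lemma 2.1. So $\Phi$ is an equivalence over every open subset of $X_1$.

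*Step 3: sheaves of algebras.* For $Y$ open, consider the homotopy fibres over the base points
$$\mathsf F(Y)=\operatorname{fib}\big(\mathsf{DQ}(Y)\xrightarrow{\operatorname{gr}}\langle\mathcal O^\times[2]\rangle(Y)\big),$$
$$\mathsf F'(Y)=\operatorname{fib}\big(\mathsf{DQ}(Y)\xrightarrow{\beta\operatorname{gr}}\langle\mathbb Z(1)[3]\rangle(Y)\big).$$
A point of $\mathsf F(Y)$ is an algebroid together with a global object of its classical limit. So every DQ-algebra on $Y$ defines one.

The exponential sequence gives a fibre sequence $\mathsf F(Y)\to\mathsf F'(Y)\to\langle\mathcal O[2]\rangle(Y)$. By (6.2), $\Phi$ induces a map $\mathsf F'(Y)\to\langle R[2]\rangle(Y_0)\times\mathcal J(Y)$. We obtain maps
$$\{\text{DQ-algebras on }Y\}/\!\cong\ \to\pi_0\mathsf F(Y)\to\pi_0\mathsf F'(Y)\to H^2(Y_0,R)\times\mathcal J(Y). \tag{7.2}$$
They commute with restriction, and their composite induces (7.1) on germs.

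Suppose that $H^1(Y,\mathcal O)=H^2(Y,\mathcal O)=0$ and that $\Phi$ is an equivalence over $Y$. Then all three maps are bijective:

- the first by Lemma 2.3(1),(2);
- the second because $\langle\mathcal O[2]\rangle(Y)$ is connected and simply connected;
- the third because an equivalence over $\langle\mathbb Z(1)[3]\rangle(Y)$ induces an equivalence of homotopy fibres.

*Step 4: points of $Z$.* Let $U$ be a Stein neighbourhood of $x\in Z$, and put $Y=U\setminus Z$. By (D) and Step 2, the hypotheses of Step 3 hold for $Y$. So the composite (7.2) is bijective for $Y$.

By Lemma 2.2(3), $U$ and $Y$ have the same DQ-algebras. Also $U_0=Y_0$ and $\mathcal J(U)=\mathcal J(Y)$. Hence the composite (7.2) is bijective for $U$. Taking the direct limit over $U$ proves that (7.1) is bijective.

This proves Theorem A. Step 3 with $Y=X$ now proves Theorem C(1). ∎

### Theorem B

By Theorem A there is an algebroid $\mathcal C=\mathcal C_{\rm can}$ of type $0$ together with a path from $\operatorname{per}(\mathcal C)$ to the base point. The space of such pairs is contractible.

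The path trivializes $\mathcal E(\mathcal C)$, so it gives an equivalence $F:\mathcal C_0\to\mathcal C|_{X_0}$. The gerbe $\operatorname{gr}\mathcal C$ and its object $F(\ell_0)$ on $X_0$ define a relative class
$$\gamma\in H^2(X,X_0;\mathcal O^\times).$$
It suffices to show that $\gamma=0$.

By (6.2), the path also shows that $\beta\gamma=0$ in $H^3(X,X_0;\mathbb Z(1))$. So $\gamma=\exp\eta$ for some $\eta\in H^2(X,X_0;\mathcal O)$. By (D) and normality,
$$H^2(X,X_0;\mathcal O)\hookrightarrow H^2(X_1,X_0;\mathcal O)=H^0(X_1,\mathrm R^1j_*\mathcal O).$$
It is therefore enough to show that $\eta$ vanishes on small standard neighbourhoods $U$. There we regard it as a class $\eta_U\in H^1(U_0,\mathcal O)$.

By Proposition 4.1, we may assume that $\mathcal C$ has an object $L$ on $U$ with endomorphism algebra $\mathcal M^0$. Up to sign, $\exp\eta_U$ is the class of the $\mathcal O^\times$-torsor of isomorphisms between $L$ and $F(\ell_0)$ in $\operatorname{gr}\mathcal C$.

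The object $F(\ell_0)$ comes from a global object of $\operatorname{fl}(\mathcal C|_{X_0})$. So local isomorphisms with $L$ give local Weyl sections $s_\alpha$ of $\mathcal M^0$. By (6.1),
$$\eta_U=\pm[\mathcal T(\mathcal M^0)]\quad\text{in }H^1(U_0,\mathcal O/\mathbb C)=H^1(U_0,\mathcal O).$$

This class lies in $K$. Indeed, lift $f\in\mathcal O(U)$ to $\hat f\in\mathcal M^0(U)$ and write $s_\alpha(f)=\hat f+tg_\alpha$ in $\mathcal M^0_2$. If $s_\alpha-s_\beta=t\{h_{\alpha\beta},\cdot\}$, then $\{h_{\alpha\beta},f\}=g_\alpha-g_\beta$.

The class is also fixed by the scalings with $|\lambda|=1$. These act on $\mathcal M^0|_U$ because the $z_i$ are homogeneous. They carry Weyl sections to Weyl sections, compatibly with the torsor structure, because $t$ has weight $2$ and the bracket has weight $-2$.

Lemma 4.2 now gives $\eta_U=0$. Hence $\gamma=0$, and $\operatorname{gr}\mathcal C_{\rm can}$ is trivial. The classical limit of $\mathcal G\otimes\mathcal C_{\rm can}$ is then the $\mathcal O^\times$-gerbe induced by $\mathcal G$. ∎

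### Theorem C(2)

Apply Lemma 2.3(3) to $\mathcal C_{\rm can}$, whose classical limit has a global object by Theorem B. For a compact Kähler space with rational singularities, $H^2(X,\mathcal O)$ is the quotient $\operatorname{Gr}^0_F$ of the Hodge filtration on $H^2(X,\mathbb C)$ [BL, §2]. So the hypothesis holds in that case. ∎

## References

- [AL] J. Alev, T. Lambre, *Comparaison de l'homologie de Hochschild et de l'homologie de Poisson pour une déformation des surfaces de Klein*, in Algebra and Operator Theory (Tashkent, 1997), Kluwer, 1998.
- [BL] B. Bakker, C. Lehn, *The global moduli theory of symplectic varieties*, J. reine angew. Math. 790 (2022).
- [Be] A. Beauville, *Symplectic singularities*, Invent. Math. 139 (2000).
- [BK] R. Bezrukavnikov, D. Kaledin, *Fedosov quantization in algebraic context*, Mosc. Math. J. 4 (2004).
- [BGNT1] P. Bressler, A. Gorokhovsky, R. Nest, B. Tsygan, *Deformation quantization of gerbes*, Adv. Math. 214 (2007).
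- [BGNT2] P. Bressler, A. Gorokhovsky, R. Nest, B. Tsygan, *On quasi-classical limits of DQ-algebroids*, Compos. Math. 153 (2017).
- [BR] P. Bressler, J. D. Rojas, *On the classification of symplectic DQ-algebroids*, arXiv version of April 2023.
- [De] P. Deligne, *Déformations de l'algèbre des fonctions d'une variété symplectique*, Selecta Math. 1 (1995).
- [Fe] B. Fedosov, *Deformation Quantization and Index Theory*, Akademie Verlag, 1996.
- [GG] W. L. Gan, V. Ginzburg, *Quantization of Slodowy slices*, Int. Math. Res. Not. (2002).
- [Kal] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. reine angew. Math. 600 (2006).
- [Kas] M. Kashiwara, *Quantization of contact manifolds*, Publ. RIMS 32 (1996).
- [KS] M. Kashiwara, P. Schapira, *Deformation quantization modules*, Astérisque 345 (2012).
- [Ko] M. Kontsevich, *Deformation quantization of algebraic varieties*, Lett. Math. Phys. 56 (2001).
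- [Lo] I. Losev, *Deformations of symplectic singularities and orbit method for semisimple Lie algebras*, Selecta Math. 28 (2022).
- [Lu] J. Lurie, *Higher Topos Theory*, Princeton University Press, 2009.
- [Ma] O. Mathieu, *Homologies associated with Poisson structures*, in Deformation Theory and Symplectic Geometry, Kluwer, 1997.
- [Na] Y. Namikawa, *Poisson deformations of affine symplectic varieties*, Duke Math. J. 156 (2011).
- [Po] P. Polesello, *Classification of deformation quantization algebroids on complex symplectic manifolds*, Publ. RIMS 44 (2008).
- [PS] P. Polesello, P. Schapira, *Stacks of quantization-deformation modules on complex symplectic manifolds*, Int. Math. Res. Not. (2004).
- [Pre] A. Premet, *Special transverse slices and their enveloping algebras*, Adv. Math. 170 (2002).
- [Pri] J. P. Pridham, *Quantisation of derived Poisson structures*, arXiv:1708.00496.
- [Sch] G. Scheja, *Riemannsche Hebbarkeitssätze für Cohomologieklassen*, Math. Ann. 144 (1961).
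- [Sl] P. Slodowy, *Simple Singularities and Simple Algebraic Groups*, Lecture Notes in Math. 815, Springer, 1980.
- [XZG] C. Xu, Z. Zhuang, H. Guenancia, *Stable degeneration, non-degenerate forms, and Kaledin's conjecture*, arXiv:2606.02401.
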